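\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{mathtools}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ceq}{\coloneqq}
\newcommand{\NP}{\textup{\textsf{NP}}}
\newcommand{\PTIME}{\textup{\textsf{P}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\unsat}{unsat}
\newcommand{\yescase}{\proofsubparagraph*{Completeness}}
\newcommand{\nocase}{\proofsubparagraph*{Soundness}}

\title{Distributed Anchors, Graph Edit Distance and the Hardness of Robust Graph Isomorphism}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Graph Edit Distance and Robust Graph Isomorphism}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Problems, reductions and completeness}
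\keywords{graph edit distance, robust graph isomorphism, gap amplification}

\begin{document}
\maketitle

\begin{abstract}
We determine how much noise the isomorphism problem tolerates on graphs of bounded degree, where the exact problem is solvable in polynomial time. For every $\eps>0$ we find a degree $d$ such that the following task is \NP-hard for every $\delta>0$: given two $d$-regular graphs on $n$ vertices, decide whether $n^\delta$ edge edits make them isomorphic or whether no bijection preserves more than an $\eps$-fraction of the edges. In particular, the edit distance of bounded-degree graphs is \NP-hard to approximate within $n^{1-\delta}$, while a factor of $O(n)$ is achievable. Earlier hardness results for robust graph isomorphism corrupt a constant fraction of the edges, and they need either an average-case hypothesis or randomised reductions to graphs of unbounded degree.

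Our reduction starts from a recent theorem of Hair and Sahai on the minimum distance of codes and has two new parts. The first is a bounded-degree gadget that, like the anchor of Breitung, Gervens, and P\"orzgen, controls fractional alignments. The second shows that, for linear constraints in large characteristic, graph powering reaches arbitrarily small soundness with a linear blow-up. For general constraints, powering is known to stall at one half.
\end{abstract}

\section{Introduction}
Two graphs that describe the same object are seldom isomorphic. A measurement may miss a few edges, and a network may change between two observations. Applications of graph comparison therefore ask for a vertex alignment under which the graphs agree as well as possible. Whether such an alignment can be found efficiently when an almost perfect one exists is a basic question about graph similarity \cite{AFK02,AKKV12,GRW18,MMS14,OWWZ14}.

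\subparagraph{Edit Distance and Edge Overlap}
Let $G,H$ be graphs of order $n$. Counting the disagreements and the agreements under a bijection $\pi\colon V(G)\to V(H)$ leads to the \emph{edit distance} and the \emph{overlap},
\[
 \ed(G,H)\ceq\min_\pi|\pi(E(G))\mathbin{\triangle}E(H)|,\qquad
 \ov(G,H)\ceq\max_\pi\frac{|\pi(E(G))\cap E(H)|}{\max\{|E(G)|,|E(H)|\}}.
\]
If both graphs are $d$-regular, then
\begin{equation}\label{eq:edov}
 \ed(G,H)=dn\,(1-\ov(G,H)).
\end{equation}
For fixed $d$, Luks's algorithm \cite{Luks82} decides in polynomial time whether the edit distance is zero. This trivially approximates the edit distance within a factor of $dn$.

\subparagraph{From Exact to Robust Isomorphism}
In \emph{robust graph isomorphism}, the input graphs have overlap close to one, and the task is to find a bijection that preserves almost all edges. O'Donnell, Wright, Wu, and Zhou \cite{OWWZ14} showed that, for graphs with $O(n)$ edges, overlap $1-\eps$ is hard to distinguish from overlap $1-\eps_0$, where $\eps_0$ is a small absolute constant. Their result assumes Feige's hypothesis on random 3XOR. They point out that worst-case reductions exist for coloured graphs, but that they know no way of removing the colours without losing the gap.

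Makarychev, Manokaran, and Sviridenko \cite{MMS14} derived the gap $1-\eps$ versus $\eps$ from the Unique Games Conjecture, a proof of which has recently been announced \cite{UGC26}. Their reduction is randomised and produces graphs of polynomial degree.

Both results allow a constant fraction of the edges to be corrupted, so they rule out only constant approximation factors for the edit distance. They leave open whether isomorphism algorithms can be made to tolerate, say, $\sqrt n$ wrong edges, and where between a constant and $n$ the approximability of the edit distance of bounded-degree graphs lies. We answer both questions.

\subparagraph{From One Anchor to Many}
Our gadget has an analogue in the \NP-hardness proof for the Gromov--Wasserstein distance by Breitung, Gervens, and P\"orzgen \cite{BGP26}. They attach a large clique, the \emph{anchor}, to both graphs. It forces every good \emph{fractional} alignment to respect the layers of the construction up to a small amount of mass, after which the cost can be bounded edge by edge.

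A heavy anchor is of no use for our purposes, because aligning the two anchors already yields a large overlap. Our anchors are instead distributed over the whole graph. Every vertex becomes a cloud, and every edge becomes a sparse pattern that fits onto no other pattern. A bijection then induces a fractional alignment of the clouds, which we analyse in two similar steps: we bound what misplaced mass can contribute, and we treat the remaining mass locally.

\subparagraph{Our Results}
All reductions in this paper are deterministic polynomial-time many-one reductions, and $n$ is the order of the input graphs.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a $d$ such that, for every $\delta>0$, it is \NP-hard to distinguish pairs of $d$-regular bipartite graphs with $\ed(G,H)\le n^\delta$ from pairs with $\ov(G,H)\le\eps$.
\end{theorem}

\begin{corollary}\label{cor:edit}
There is a $d$ such that, for every $\delta>0$, the edit distance of $d$-regular graphs cannot be approximated within a factor of $n^{1-\delta}$ in polynomial time, unless $\PTIME=\NP$.
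\end{corollary}

The exponent in \cref{cor:edit} is optimal by Luks's algorithm. In \cref{thm:main}, the degree has to grow as $\eps$ decreases, and $n^\delta$ cannot be replaced by $n^{o(1)}$ unless \NP{} has subexponential-time algorithms (see \cref{sec:robust}).

The proof passes through \emph{affine games}, which are binary constraint systems whose constraints are linear equations over a prime field. Distributed anchors turn the value of such a game into an overlap, up to an arbitrarily small error (\cref{thm:anchor}). It then remains to construct hard games in which only $n^\delta$ constraints fail in the YES-case. Parallel repetition is too expensive for this, since squaring a game of size $n$ turns one violated constraint into about $n$ of them. We show instead that graph powering reaches arbitrarily small soundness when the characteristic is large (\cref{thm:power}).

\cref{thm:main} uses the inapproximability of the minimum distance problem from a recent preprint of Hair and Sahai \cite{HS26} as a black box. The weaker gap $1-\eps$ versus $\eps$ for regular graphs of bounded degree does not depend on this preprint or on unique games (\cref{rem:hastad}).

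\subsection*{Related Work}
The edit distance has no polynomial-time approximation scheme \cite{AKKV12} and is \NP-hard to compute on trees \cite{GRW18}. An additive error of $\eps n^2$ is achievable in quasipolynomial time \cite{AFK02}; see \cite{DGNN26} for recent work on this dense regime. Unique games are not a suitable source for \cref{thm:main}, since their minimum number of violated constraints can be approximated within a logarithmic factor \cite{GT06}.

Comparing the graph of a linear system with that of its homogeneous version goes back to Cai, F\"urer, and Immerman \cite{CFI92}. The closest precursor of our graphs is the reduction of \cite{MMS14}, which joins clouds of polynomial size by dense random patterns and decodes a labelling by sampling. We need constant degree and much smaller clouds. Our greedy search for many small, mutually dissimilar graphs follows Goldreich and Wigderson \cite{GW21}.

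Graph powering, and its alternation with alphabet reduction, are due to Dinur \cite{Dinur07}. Bogdanov \cite{Bog05} showed that powering does not in general push the soundness below $\frac12$. Dikstein and Dinur \cite{DD24} traced this failure to solutions on covers of the constraint graph, and our analysis is guided by their explanation. For general constraints, small soundness at almost linear size was obtained with low-degree polynomials \cite{MR10} and with high-dimensional expanders \cite{BMV24}. Harsha, Khot, Lee, and Thiruvenkatachari \cite{HKLT19} constructed games with linear constraints whose completeness error and soundness are both inverse polylogarithmic. We keep the soundness constant but need a far smaller completeness error.

\section{Preliminaries}\label{sec:prelim}
We write $[N]\ceq\{1,\dots,N\}$, take logarithms to base two, and denote the Euclidean norm by $\norm{\cdot}$. Graphs are finite and simple. Throughout, $p$ is a fixed prime and $\F$ is the field with $p$ elements.

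\subparagraph*{Linear Systems}
A \emph{$4$-system} $S$ is a multiset of $|S|$ equations of the form $c_1z_{i_1}+\dots+c_4z_{i_4}=b$ over $\F$. Zero coefficients and repeated variables are allowed. We let $\viol(S)$ be the least number of equations violated by an assignment, and $\unsat(S)\ceq\viol(S)/|S|$.

\subparagraph*{Affine Games}
An \emph{affine game} $\Gamma$ of \emph{dimension} $a$ has a vertex set $V$ and a multiset of $|\Gamma|$ constraints. A constraint \emph{from $u$ to $v$} is a tuple $(u,v,L,L',b)$ with $L,L'\in\F^{(2a+1)\times a}$ and $b\in\F^{2a+1}$. A \emph{labelling} $z\colon V\to\F^a$ satisfies it if
\[
 Lz_u+L'z_v=b.
\]
By Gaussian elimination, every linear system in $(z_u,z_v)$ can be written in this form, including empty and inconsistent ones. Constraints with $u=v$ are \emph{loops}. We abbreviate a constraint by $(u,v)$ when only its ends matter.

We define $\viol(\Gamma)$ and $\unsat(\Gamma)$ as for systems. The \emph{value} $\val(\Gamma)$ is the largest fraction of constraints with $Lz^1_u+L'z^2_v=b$, taken over all \emph{pairs} of labellings $z^1,z^2$. Thus $\val(\Gamma)\ge1-\unsat(\Gamma)$.

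\subparagraph*{Expansion}
A game is \emph{$D$-regular} if the matrix $A$ that counts the constraints from $u$ to $v$ is symmetric and has all row sums equal to $D$. It is \emph{expanding} if, in addition, every vertex has a loop and
\begin{equation}\label{eq:poincare}
 \sum_{u,v\in V}A(u,v)\,(h(u)-h(v))^2\ \ge\ 4\sum_{u\in V}(h(u)-\bar h)^2
\end{equation}
for all $h\colon V\to\mathbb R$, where $\bar h$ is the mean of $h$. Summing over coordinates extends \eqref{eq:poincare} to vector-valued $h$. A \emph{walk} of length $j$ is a sequence of $j$ constraints, each starting where its predecessor ends. The ball $B(w,j)$ consists of the ends of all walks of length at most $j$ from $w$. In an expanding game, $|B(w,j)|\le D^j$ because of the loops.

\subparagraph*{Results from the Literature}
We use the following four facts.
\begin{description}
\item[(F1)] There is a $d_0$ such that, for every $N\ge1$, a symmetric $N\times N$ matrix of nonnegative integers with row sums $d_0$ that satisfies \eqref{eq:poincare} can be computed in time polynomial in $N$. (Take the expanders of \cite[Section 2]{Dinur07} and multiply their edges.)
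\item[(F2)] If $T\colon\F^a\to\F$ violates $T(x)+T(y)=T(x+y)$ on a $\beta$-fraction of the pairs $(x,y)$, then $T$ differs from some linear function on at most a $6\beta$-fraction of the points \cite{BLR93}, \cite[Chapter 2]{Gol17}.
\item[(F3)] For every $\eta>0$, it is \NP-hard to distinguish $\unsat(S)\le\eta$ from $\unsat(S)\ge1-\frac1p-\eta$ for systems over $\F$ with three variables per equation \cite{Has01}.
\item[(F4)] Fix $0<\eta<1$. Given a parity-check matrix of a code $C\subseteq\F^N$ and a positive integer $R$, it is \NP-hard to distinguish minimum distance at most $R$ from minimum distance greater than $N^{1-\eta}R$. The zero code has distance $\infty$ \cite[Theorem 1.6]{HS26}.
\end{description}

\section{From Affine Games to Graphs}\label{sec:anchor}
In this section, we show that the overlap of uncoloured regular graphs can express the value of any regular affine game.

\begin{theorem}\label{thm:anchor}
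For all $p,D,a$ and $0<\xi<1$ there are a $d$ and a polynomial-time algorithm with the following property. Given a $D$-regular affine game $\Gamma$ of dimension $a$ on $|V|\ge2$ vertices, it outputs $d$-regular bipartite graphs $G,H$ of order $n$, where $|V|\le n=O(|V|\log|V|)$, such that
\[
 \val(\Gamma)\le\ov(G,H)\le\val(\Gamma)+\xi.
\]
\end{theorem}

The anchors are provided by the next lemma. A relation $R\subseteq Y\times Y$ is \emph{$\ell$-regular} if every element of $Y$ occurs exactly $\ell$ times in each coordinate. Its transpose is denoted by $R^\top$. Two $\ell$-regular relations $R,R'$ are \emph{$\gamma$-far} if $|(f\times g)(R)\cap R'|\le\gamma\ell|Y|$ for all permutations $f,g$ of $Y$.

\begin{lemma}\label{lem:patterns}
For every $0<\gamma<1$ there is an $\ell$ such that the following holds for every fixed $q$. Given $K\ge2$ colours, partitioned into blocks of size at most $q$, one can compute in time polynomial in $K$ a set $Y$ of size $M=O(\log K)$ and an $\ell$-regular relation $R_\kappa\subseteq Y\times Y$ for each colour $\kappa$, such that:
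\begin{description}
\item[\textup{(A1)}] $|R_\kappa\cap(S\times T)|\le(1+\gamma)\frac{\ell}{M}|S||T|+\gamma\ell(|S|+|T|)$ for all $S,T\subseteq Y$;
\item[\textup{(A2)}] $R_\kappa$ is $\gamma$-far from $R_{\kappa'}$ for all $\kappa'\ne\kappa$, and from $R_{\kappa'}^\top$ for all $\kappa'$;
\item[\textup{(A3)}] distinct colours in the same block have disjoint relations.
\end{description}
\end{lemma}

\subparagraph*{The Construction}
Let $\Lambda\ceq Dp^a$, $\eta\ceq\xi/(6\Lambda)$, and $\gamma\ceq\eta^2$. A colour is a pair $(\alpha,r)$ of a constraint $\alpha$ and a vector $r\in\F^{2a+1}$. For each ordered pair $(u,v)$, the colours of all constraints from $u$ to $v$ form one block. We apply \cref{lem:patterns} with $q\ceq Dp^{2a+1}$.

A \emph{cloud} is a triple $(u,i,x)\in V\times\{1,2\}\times\F^a$. For each constraint $\alpha=(u,v,L,L',b)$ and all $x,x'\in\F^a$, there is a \emph{link} from $(u,1,x)$ to $(v,2,x')$. Its colour is
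\[
 (\alpha,\ Lx+L'x')\ \text{ in }G,\qquad(\alpha,\ Lx+L'x'-b)\ \text{ in }H.
\]
The vertices of both graphs are the pairs $(s,y)$ of a cloud $s$ and an element $y\in Y$. A link of colour $\kappa$ from $s$ to $t$ contributes the edges $(s,y)(t,y')$ with $(y,y')\in R_\kappa$.

Every cloud lies on exactly $\Lambda$ links, and parallel links have distinct colours from one block. By (A3), the graphs are therefore simple and $d$-regular for $d\ceq\ell\Lambda$. They are bipartite and have order $2p^aM|V|$.

\subparagraph*{Overview of the Proof}
Translating the clouds by a pair of labellings preserves the colours of all links whose constraint is satisfied. This gives the lower bound. Conversely, a bijection induces a doubly stochastic matrix $Q$ on the clouds. By (A1), the small entries of $Q$ preserve few edges. There are only boundedly many large entries in each row, and by (A2) they preserve few edges unless the colours match. What remains is a quadratic form in $Q$, which is at most the expected value of a pair of labellings sampled from $Q$. The full proofs are in Appendix~\ref{app:anchor}.

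\section{Powering in Large Characteristic}\label{sec:power}
Let $\Gamma$ be an expanding $D$-regular game of dimension $a$. An assignment $B(w,j)\to\F^a$ is \emph{valid} if it satisfies all constraints with both ends in $B(w,j)$. For $J\ge1$, the \emph{power} $\Gamma^J$ is the following game on the same vertices. The label of $u$ is an assignment $z^u\colon B(u,2J)\to\F^a$, padded to dimension $aD^{2J}$. For every vertex $w$ and every ordered pair of walks of length $J$ from $w$, ending in $u$ and $v$, there is a constraint from $u$ to $v$. It requires that $z^u$ and $z^v$ have the same restriction to $B(w,J)$ and that this restriction is valid.

These requirements are linear equations, and the constraints are counted by the matrix $A^{2J}$. Hence $\Gamma^J$ is a $D^{2J}$-regular affine game.

\begin{theorem}\label{thm:power}
Let $0<\eps<1$ and $p>3/\eps$. For every expanding $D$-regular affine game $\Gamma$ over $\F$ and every $J\ge1$,
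\[
 \unsat(\Gamma^J)\ \ge\ \min\Big\{1-\eps,\ \frac{\eps^4J}{2^{12}D^2}\,\unsat(\Gamma)\Big\}.
\]
Moreover, $\val(\Gamma^J)=1-\unsat(\Gamma^J)$ and $\viol(\Gamma^J)\le D^{3J}\viol(\Gamma)$.
\end{theorem}

The new feature is the term $1-\eps$. Some assumption on $p$ is necessary, since Bogdanov's example \cite{Bog05} consists of the equations $z_u+z_v=1$ over the field with two elements.

\subparagraph*{Overview of the Proof}
Fix a labelling of $\Gamma^J$ that satisfies an $\eps$-fraction of the constraints. The end of a random walk of length $j$ from $w$ has an opinion on $B(w,j)$. On average over $w$, the probability that two such opinions are equal and valid does not increase with $j$. It stays above $\eps$, so there is a step at which it barely changes. At this step, the popular opinions of neighbouring vertices correspond one-to-one. By expansion, almost all vertices have the same number $s$ of popular opinions, and $1\le s\le3/\eps$.

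We have thus found an approximate solution on an $s$-fold cover of $\Gamma$. For general constraints, the argument would end here. In our setting $s$ is invertible in $\F$, and the average of $s$ solutions of a linear system is again a solution. Averaging over the sheets therefore yields a good labelling of $\Gamma$ itself. The full proof is in Appendix~\ref{app:power}.

\section{Hardness of Affine Games}\label{sec:games}
We now construct the games to which \cref{thm:anchor} will be applied.

\begin{theorem}\label{thm:games}
For every $0<\eps\le\frac12$ and every prime $p>3/\eps$ there are $D,a$ such that, for every $\delta>0$, it is \NP-hard to distinguish $D$-regular affine games of dimension $a$ with $\viol(\Gamma)\le|\Gamma|^\delta$ from those with $\val(\Gamma)\le\eps$. This remains true if $|\Gamma|$ is required to exceed any given constant.
\end{theorem}

We need three lemmas, which are proved in Appendix~\ref{app:games}. The first makes the parity checks in (F4) sparse. Splitting them directly would square the size and halve the exponent. We avoid this loss by a recursion in the style of \cite{ABSS97}.

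\begin{lemma}\label{lem:sparse}
For every $0<\eta<\frac13$, it is \NP-hard to distinguish $4$-systems with $\viol(S)\le|S|^\eta$ from those with $\unsat(S)\ge|S|^{-2\eta}$, even if $|S|$ is required to exceed any given constant.
\end{lemma}

The other two are linear versions of the standard degree and alphabet reductions \cite{PY91,Dinur07}. In both, we also keep track of the number of violated constraints.

\begin{lemma}\label{lem:degree}
Let $D_0\ceq5d_0+1$. Every $4$-system $S$ can be turned in polynomial time into an expanding $D_0$-regular game $\Gamma_S$ of dimension $4$ on $|S|$ vertices with $\viol(\Gamma_S)=\viol(S)$.
\end{lemma}

\begin{lemma}\label{lem:alphabet}
For fixed $a$, every regular game $\Gamma$ of dimension $a$ can be turned in polynomial time into a $4$-system $S$ with
\[
 |S|=2p^{4a+1}|\Gamma|,\qquad\viol(S)\le p^{4a+1}\viol(\Gamma),\qquad\unsat(S)\ge\unsat(\Gamma)/96.
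\]
\end{lemma}

\begin{proof}[Proof of \cref{thm:games}]
Choose $J\ceq\lceil192\cdot2^{12}D_0^3\eps^{-4}\rceil$, and let $D\ceq D_0^{2J}$ and $a\ceq4D$. Since $\unsat(\Gamma_S)=\unsat(S)/D_0$, \cref{thm:power} gives
\begin{equation}\label{eq:step}
 \unsat(\Gamma_S^J)\ge\min\{1-\eps,\ 192\unsat(S)\},\qquad\viol(\Gamma_S^J)\le D_0^{3J}\viol(S).
\end{equation}
One \emph{round} replaces $S$ by the system $S'$ that \cref{lem:alphabet} produces from $\Gamma_S^J$. As $\eps\le\frac12$, we have $\unsat(S')\ge\min\{\frac1{192},2\unsat(S)\}$. A round multiplies both the size and $\viol$ by at most $K\ceq2p^{4a+1}D_0^{3J}$. None of these constants depends on $\delta$.

We may assume $\delta<1$. Take $S_0$ from \cref{lem:sparse} with $\eta\ceq\delta/(2+4\log K)$. Perform $r\ceq\lceil2\eta\log|S_0|\rceil$ rounds to obtain $S_r$, and output $\Gamma\ceq\Gamma_{S_r}^J$. Then $|S_0|\le|\Gamma|\le K^{r+1}|S_0|$, so the reduction runs in polynomial time.

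\yescase If $\viol(S_0)\le|S_0|^\eta$, then
\[
 \viol(\Gamma)\le K^{r+1}|S_0|^\eta\le K^2|S_0|^{\eta(1+2\log K)}=K^2|S_0|^{\delta/2},
\]
which is at most $|\Gamma|^\delta$ once $|S_0|$ is large enough.

\nocase If $\unsat(S_0)\ge|S_0|^{-2\eta}$, then $\unsat(S_r)\ge\frac1{192}$. Now \eqref{eq:step} gives $\unsat(\Gamma)\ge1-\eps$, and hence $\val(\Gamma)\le\eps$ by \cref{thm:power}.
\end{proof}

\section{Hardness of Robust Graph Isomorphism}\label{sec:robust}
It remains to put the two reductions together.

\begin{proof}[Proof of \cref{thm:main}]
We may assume $\eps<1$. Fix a prime $p>6/\eps$, take $\Gamma$ from \cref{thm:games} with parameters $\eps/2$ and $\delta/2$, and apply \cref{thm:anchor} with $\xi\ceq\eps/2$. The degree $d$ depends only on $\eps$. In the NO-case, $\ov(G,H)\le\eps$. In the YES-case, \eqref{eq:edov} and $\ov(G,H)\ge1-\unsat(\Gamma)$ give
\[
 \ed(G,H)\le\frac{dn}{|\Gamma|}\,\viol(\Gamma)=O\big(|\Gamma|^{\delta/2}\log|\Gamma|\big).
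\]
Since $|\Gamma|\le Dn$, this is at most $n^\delta$ for sufficiently large instances.
\end{proof}

\begin{proof}[Proof of \cref{cor:edit}]
Apply \cref{thm:main} with parameters $\frac12$ and $\delta/2$, noting that the construction has $d\ge2$. An $n^{1-\delta}$-approximation returns at most $n^{1-\delta/2}$ in the YES-case. In the NO-case, the edit distance is at least $dn/2\ge n$.
\end{proof}

\begin{remark}\label{rem:hastad}
We can also start from a system $S$ as in (F3) and apply \cref{thm:anchor} directly to $\Gamma_S^J$, with the same constants as in the proof of \cref{thm:main}. By \eqref{eq:step}, the overlap is at least $1-D_0^J\eta$ in the YES-case and, for small $\eta$, at most $\eps$ in the NO-case. As $\eta$ is arbitrary, this proves the gap $1-\eps$ versus $\eps$ for $d$-regular graphs without (F4).
\end{remark}

\subparagraph*{Optimality}
Two $d$-regular graphs satisfy $\ed(G,H)\le k$ if and only if deleting at most $k/2$ edges from each makes them isomorphic. By \cite{Luks82}, this can be tested in time $n^{O(k+1)}$ for fixed $d$. Hence \cref{thm:main} with $n^{o(1)}$ in place of $n^\delta$ would give algorithms of running time $2^{n^{o(1)}}$ for all of \NP. Furthermore, any two $d$-regular bipartite graphs of the same order have overlap at least $1/d$, as one sees by aligning two perfect matchings. So $d$ must depend on $\eps$.

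\section{Concluding Remarks}
We have shown that, for graphs of bounded degree, $n^\delta$ wrong edges are enough to make it \NP-hard to recover even a small part of an isomorphism. This determines the approximability of their edit distance up to the term $\delta$ in the exponent.

Several questions remain. Our degrees are very large, and we do not know whether \cref{cor:edit} holds for cubic graphs. For graphs of unbounded degree, an isomorphism test gives a factor of $O(n^2)$, so the correct exponent may lie anywhere between one and two. Finally, it would be interesting to make the overlap in the NO-case polynomially small. This would give polynomial inapproximability of the maximum quadratic assignment problem, for which an $O(\sqrt n)$-approximation is known \cite{MMS14}.

\paragraph*{AI Disclosure}
This paper, including its proofs, was produced by an AI system.

\appendix

\section{Proofs Omitted from Section~\ref{sec:anchor}}\label{app:anchor}

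\begin{proof}[Proof of \cref{lem:patterns}]
Let $\beta\ceq e^{\gamma/(1+\gamma)}/(1+\gamma)$, which is less than one. Choose $\ell$ so large that
\[
 \gamma\ell\ge40\qquad\text{and}\qquad e^4\gamma^{-2}\beta^{\gamma\ell-2}\le\tfrac15.
\]
Let $m$ be the least integer with $m\ge\max\{2q\ell,(81/\gamma)^2\}$ and $m^m\ge8K$. Then $m=O(\log K)$. Since $m^m\le em(m-1)^{m-1}$, minimality also gives $m^m=K^{O(1)}$. Put $Y\ceq[\ell]\times[m]$ and $M\ceq\ell m\le m^2$.

We choose the relations one at a time. To see that a suitable next relation always exists, let $R$ be the union, over all $(i,j)\in[\ell]^2$, of independent uniformly random perfect matchings from $\{i\}\times[m]$ to $\{j\}\times[m]$. Then $R$ is $\ell$-regular. For $k\le m$ we have $m!/(m-k)!\ge(m!)^{k/m}\ge(m/e)^k$. Hence every fixed $F\subseteq Y\times Y$ satisfies
\begin{equation}\label{eq:contain}
 \Pr[F\subseteq R]\le(e/m)^{|F|}.
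\end{equation}

\begin{claim}
The relation $R$ violates \textup{(A1)} with probability at most $\frac14$.
\end{claim}
\begin{claimproof}
Fix non-empty $S,T\subseteq Y$, and let $k\ceq\max\{|S|,|T|\}$ and $x\ceq k/M$. The variable $X\ceq|R\cap(S\times T)|$ is a sum of independent hypergeometric variables and has mean $\mu=\ell|S||T|/M\le\ell kx$. Their moment generating functions are dominated by the corresponding binomial ones \cite[Theorem 4]{Hoe63}, so the Chernoff bound applies. For $t\ceq(1+\gamma)\mu+\gamma\ell k$ and $r\ceq\mu/t$, it reads
\[
 \Pr[X\ge t]\le(re^{1-r})^t.
\]
From $r\le1/(1+\gamma)$ we get $re^{1-r}\le\beta$, and from $r\le x/\gamma$ we get $re^{1-r}\le ex/\gamma$. As $t\ge\gamma\ell k$, it follows that
\[
 \Pr[X\ge t]\le(ex/\gamma)^{2k}\beta^{(\gamma\ell-2)k}.
\]
At most $(e/x)^{2k}$ pairs $(S,T)$ have a given value of $k$. The total failure probability is thus at most $\sum_{k\ge1}5^{-k}=\frac14$.
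\end{claimproof}

\begin{claim}
With probability at least $\frac34$, the relation $R$ is $\gamma$-far from $R^\top$, from all earlier relations, and from their transposes.
\end{claim}
\begin{claimproof}
Fix permutations $f,g$ of $Y$ and let $t\ceq\lceil\gamma\ell M/4\rceil$. For a fixed $\ell$-regular relation $R'$, \eqref{eq:contain} gives
\[
 \Pr\big[|(f\times g)(R)\cap R'|\ge t\big]\le\binom{\ell M}{t}\Big(\frac em\Big)^t\le\Big(\frac{4e^2}{\gamma m}\Big)^t.
\]
For $R^\top$, consider the permutation $\tau(y,y')\ceq(g(y'),f(y))$ of $Y\times Y$. It has at most $M$ fixed points. If $|(f\times g)(R)\cap R^\top|>\gamma\ell M$, then more than $(\gamma\ell-1)M$ non-fixed pairs $z$ satisfy $z,\tau(z)\in R$. The cycles of $\tau$ are $3$-colourable and $(\gamma\ell-1)/3\ge\gamma\ell/4$. So some set $F$ of $t$ such pairs is disjoint from $\tau(F)$. By \eqref{eq:contain}, applied to $F\cup\tau(F)$, this happens with probability at most
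\[
 \binom{M^2}{t}\Big(\frac em\Big)^{2t}\le\Big(\frac{e^3\ell^2}{t}\Big)^t\le\Big(\frac{4e^3}{\gamma m}\Big)^t.
\]
Since $4e^3<81$, both bounds are at most $m^{-t/2}\le m^{-5M}$. There are at most $M^{2M}\le m^{4M}$ choices of $(f,g)$ and at most $2K$ relations to compare with. The total failure probability is at most $2Km^{-M}\le\frac14$.
\end{claimproof}

Fix an outcome $R$ that satisfies (A1) and the conclusion of the second claim. Both properties are preserved if $R$ is replaced by $(f\times\mathrm{id})(R)$ for a permutation $f$. We use this freedom to obtain (A3).

Let $Z$ be the union of the earlier relations in the current block. Call $(y,\tilde y)$ \emph{forbidden} if $(y,y')\in R$ and $(\tilde y,y')\in Z$ for some $y'$. Every element occurs in at most $q\ell^2\le M/2$ forbidden pairs in each coordinate. By Hall's theorem, some permutation $f$ avoids all forbidden pairs, and then $(f\times\mathrm{id})(R)$ is disjoint from $Z$.

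Being $\gamma$-far is symmetric and is preserved when both relations are transposed. So the enlarged family satisfies (A1)--(A3).

Finally, we find the next relation by exhaustive search. There are at most $M^{\ell M}\le(m^m)^{2\ell^2}$ candidates. Each is tested against $4^M$ pairs of sets, and against at most $M^{2M}$ pairs of permutations for each of at most $2K$ relations. All these numbers are polynomial in $K$.
\end{proof}

\begin{proof}[Proof of \cref{theorem-placeholder-free}]
\renewcommand{\qedsymbol}{}
\end{proof}
\vspace{-2\baselineskip}

\begin{proof}[Proof of \cref{thm:anchor}]
Let $G,H$ be the graphs constructed in \cref{sec:anchor}. Every constraint has $p^{2a}$ links, and every link has $\ell M$ edges.

\yescase Given labellings $z^1,z^2$, map $((u,i,x),y)$ to $((u,i,x+z^i_u),y)$. Suppose that $\alpha=(u,v,L,L',b)$ satisfies $Lz^1_u+L'z^2_v=b$. Then
\[
 L(x+z^1_u)+L'(x'+z^2_v)-b=Lx+L'x'
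\]
for all $x,x'$. So every link of $\alpha$ in $G$ is mapped to a link of the same colour in $H$, and all its edges are preserved. This shows $\ov(G,H)\ge\val(\Gamma)$.

\nocase Fix a bijection $\pi\colon V(G)\to V(H)$. For clouds $s,s'$ let
\[
 Y_{s,s'}\ceq\{y\in Y\mid\pi(s,y)\in\{s'\}\times Y\},\qquad Q(s,s')\ceq|Y_{s,s'}|/M.
\]
The matrix $Q$ is doubly stochastic.

Fix a link $\lambda$ of $G$ from $s$ to $t$, with colour $\kappa$. A \emph{target} is a link of $H$ together with one of the two orderings $(s',t')$ of its ends. We denote a target by $(s',t')$ and count parallel links separately in sums. A target is a \emph{match} if its link has colour $\kappa$ and goes from $s'$ to $t'$. The colour determines the constraint, so distinct matches have distinct pairs of ends. Therefore
\[
 W(\lambda)\ceq\sum_{\text{matches }(s',t')}Q(s,s')Q(t,t')\le1.
\]

\begin{claim}\label{claim:link}
The fraction of the edges of $\lambda$ that $\pi$ preserves is at most $W(\lambda)+\xi$.
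\end{claim}
\begin{claimproof}
Let $P(s',t')$ be the fraction of the edges of $\lambda$ that are mapped onto edges of the target $(s',t')$, with the end in $s$ going to $s'$. We have to bound the sum of $P$ over all targets. Applying (A1) to $Y_{s,s'}$ and $Y_{t,t'}$ gives
\begin{equation}\label{eq:mix}
 P(s',t')\le(1+\gamma)Q(s,s')Q(t,t')+\gamma\big(Q(s,s')+Q(t,t')\big).
\end{equation}
On $Y_{s,s'}$ and on $Y_{t,t'}$, the map $\pi$ induces injections into $Y$, and these extend to permutations. By (A2), every target that is not a match hence satisfies $P(s',t')\le\gamma$.

Each cloud is the first end of $\Lambda$ targets and the second end of $\Lambda$ targets, so
\[
 \sum_{\text{targets}}Q(s,s')=\sum_{\text{targets}}Q(t,t')=\Lambda.
\]
In particular, at most $\Lambda/\eta$ targets have $Q(s,s')\ge\eta$. Those among them that are not matches contribute at most $\gamma\Lambda/\eta$ in total.

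For all other targets we use \eqref{eq:mix}. Its second term sums to at most $2\gamma\Lambda$. Its first term sums to at most $W(\lambda)+\gamma$ over the matches, and to at most $2\eta\Lambda$ over the targets with $Q(s,s')<\eta$. Since $\gamma=\eta^2$, the total is at most
\[
 W(\lambda)+\gamma+2\eta\Lambda+2\gamma\Lambda+\gamma\Lambda/\eta\le W(\lambda)+6\eta\Lambda,
\]
and $6\eta\Lambda=\xi$.
\end{claimproof}

It remains to show that the mean of $W(\lambda)$ is at most $\val(\Gamma)$. We sample two labellings. Independently for each $(u,i)\in V\times\{1,2\}$, choose $x\in\F^a$ uniformly, and then choose a cloud $s'$ with probability $Q((u,i,x),s')$. If $s'=(u,i,\tilde x)$ for some $\tilde x$, put $z^i_u\ceq\tilde x-x$. Otherwise put $z^i_u\ceq0$.

Consider a constraint $\alpha=(u,v,L,L',b)$. The vectors $x,x'$ chosen for $(u,1)$ and $(v,2)$ determine a uniformly random link $\lambda$ of $\alpha$. Given $\lambda$, the two chosen clouds are the ends of a match with probability $W(\lambda)$. In this event they have the form $(u,1,\tilde x)$ and $(v,2,\tilde x')$ with
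\[
 L\tilde x+L'\tilde x'-b=Lx+L'x',
\]
which means that $Lz^1_u+L'z^2_v=b$. The expected fraction of satisfied constraints is thus at least the mean of $W(\lambda)$. Together with \cref{claim:link}, this gives $\ov(G,H)\le\val(\Gamma)+\xi$.
\end{proof}

\section{Proofs Omitted from Section~\ref{sec:power}}\label{app:power}

\begin{proof}[Proof of \cref{thm:power}]
We begin with the bound on $\viol$. Restrict an optimal labelling of $\Gamma$ to all balls. The $D^{2J}$ constraints of $\Gamma^J$ that belong to $w$ hold unless $B(w,J)$ contains a violated constraint of $\Gamma$. Each constraint lies in at most $D^J$ such balls. Hence $\viol(\Gamma^J)\le D^{3J}\viol(\Gamma)$.

Let $N\ceq|V|$ and consider any labelling $(z^u)_{u\in V}$ of $\Gamma^J$. For $0\le j\le J$, let $\Sigma_j(w)$ be the set of valid assignments on $B(w,j)$. For $\sigma\in\Sigma_j(w)$ define
\[
 f_{j,w}(\sigma)\ceq\Pr\big[z^u|_{B(w,j)}=\sigma\big],
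\]
where $u$ is the end of a uniformly random walk of length $j$ from $w$. This is well defined because $B(w,j)\subseteq B(u,2J)$. The entries of $f_{j,w}$ are nonnegative and sum to at most one. Let
\[
 c_j\ceq\frac1N\sum_{w\in V}\norm{f_{j,w}}^2.
\]
Then $c_0\le1$, and $c_J$ is exactly the fraction of satisfied constraints of $\Gamma^J$.

A pair of labellings, with associated vectors $f$ and $f'$, satisfies a fraction $\frac1N\sum_w\langle f_{J,w},f'_{J,w}\rangle$ of the constraints. By Cauchy--Schwarz, this is at most $1-\unsat(\Gamma^J)$. Hence $\val(\Gamma^J)=1-\unsat(\Gamma^J)$.

From now on, let the labelling be optimal. If $c_J<\eps$, there is nothing left to prove. So assume $c_J\ge\eps$ and put $\Delta\ceq(1-c_J)/J$. We will show that $\unsat(\Gamma)\le2^{12}D^2\eps^{-4}\Delta$.

\proofsubparagraph{Comparing Neighbours}
Let $j<J$ and let $(w,v)$ be a constraint of $\Gamma$. For $\tau\in\Sigma_{j+1}(w)$, let $g_{w,v}(\tau)$ be the probability that $z^u|_{B(w,j+1)}=\tau$, where $u$ is now the end of a random walk of length $j$ from $v$. Since $B(v,j)\subseteq B(w,j+1)$, every such $\tau$ extends exactly one $\sigma\in\Sigma_j(v)$, and
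\begin{equation}\label{eq:refine}
 \sum_{\tau\text{ extends }\sigma}g_{w,v}(\tau)\le f_{j,v}(\sigma).
\end{equation}
For each $\sigma\in\Sigma_j(v)$, let $\iota(\sigma)$ be an extension in $\Sigma_{j+1}(w)$ that maximises $g_{w,v}$. If there is no extension, let $\iota(\sigma)$ be a new dummy coordinate, on which $g_{w,v}$ and $f_{j+1,w}$ vanish. The map $\iota$ is injective. Let $\tilde f_{w,v}$ have the entry $f_{j,v}(\sigma)$ at $\iota(\sigma)$ and zeros elsewhere, and define
\[
 E(w,v)\ceq\norm{\tilde f_{w,v}-f_{j+1,w}}^2.
\]

\begin{claim}\label{claim:energy}
The mean of $E(w,v)$ over all constraints is at most $3(c_j-c_{j+1})$. In particular, $c_j\ge c_{j+1}$.
\end{claim}
\begin{claimproof}
Let
\[
 X(w,v)\ceq\norm{f_{j,v}}^2-\norm{g_{w,v}}^2,\qquad Z(w,v)\ceq\norm{g_{w,v}-f_{j+1,w}}^2.
\]
The vector $f_{j+1,w}$ is the mean of $g_{w,v}$ over the $D$ constraints leaving $w$. So the mean of $Z$ equals the mean of $\norm{g_{w,v}}^2$ minus $c_{j+1}$. By regularity, the mean of $\norm{f_{j,v}}^2$ is $c_j$. Hence the mean of $X+Z$ is $c_j-c_{j+1}$.

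Fix $(w,v)$ and abbreviate $f_\sigma\ceq f_{j,v}(\sigma)$ and $m_\sigma\ceq g_{w,v}(\iota(\sigma))$. By \eqref{eq:refine}, we have $0\le m_\sigma\le f_\sigma$ and $\norm{g_{w,v}}^2\le\sum_\sigma m_\sigma f_\sigma$. Therefore
\[
 X\ge\sum_\sigma f_\sigma(f_\sigma-m_\sigma)\ge\sum_\sigma(f_\sigma-m_\sigma)^2.
\]
The extensions of $\sigma$ other than $\iota(\sigma)$ have total mass at most $f_\sigma-m_\sigma$ under $g_{w,v}$. Thus
\[
 \norm{\tilde f_{w,v}-g_{w,v}}^2\le2\sum_\sigma(f_\sigma-m_\sigma)^2\le2X.
\]
The triangle inequality and Cauchy--Schwarz now give $E\le(\sqrt{2X}+\sqrt Z)^2\le3(X+Z)$.
\end{claimproof}

As $c_0\le1$, some $j<J$ satisfies $c_j-c_{j+1}\le\Delta$. We fix this $j$. By \cref{claim:energy},
\begin{equation}\label{eq:total}
 \sum_{(w,v)}E(w,v)\le3DN\Delta\qquad\text{and}\qquad c_{j+1}\ge c_J\ge\eps.
\end{equation}

\proofsubparagraph{Choosing a Threshold}
Let $\phi_w$ and $\psi_w$ list the entries of $f_{j,w}$ and $f_{j+1,w}$, respectively, in non-increasing order, followed by infinitely many zeros. Let $\bar\psi$ be the mean of the $\psi_w$.

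\begin{claim}\label{claim:profile}
$\sum_w\norm{\psi_w-\bar\psi}^2\le3D^2N\Delta$.
\end{claim}
\begin{claimproof}
By the rearrangement inequality, sorting two vectors does not increase their distance. So $\norm{\phi_v-\psi_w}^2\le E(w,v)$ for every constraint $(w,v)$. Using this also for a loop at $v$, we obtain
\[
 \norm{\psi_w-\psi_v}^2\le2E(w,v)+2E(v,v).
\]
By \eqref{eq:total}, the sum of the right-hand side over all constraints is at most $(2+2D)\cdot3DN\Delta\le12D^2N\Delta$. Now apply \eqref{eq:poincare}.
\end{claimproof}

The largest entry of $f_{j+1,w}$ is at least $\norm{f_{j+1,w}}^2$, so $\bar\psi(1)\ge c_{j+1}\ge\eps$. Let $k\ceq\lceil2/\eps\rceil$, and note that $k\le3/\eps<p$. The sequence $\bar\psi$ is non-increasing with sum at most one, so $\bar\psi(k+1)\le\eps/2$. Hence there is an $s\in[k]$ with
\[
 \bar\psi(s)-\bar\psi(s+1)\ge\frac{\eps}{2k}\ge4\rho,\qquad\text{where }\rho\ceq\frac{\eps^2}{24}.
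\]
Let $\theta\ceq\frac12(\bar\psi(s)+\bar\psi(s+1))$, so that $\theta\ge2\rho$. The popular opinions at $w$ are
\[
 S_w\ceq\{\sigma\in\Sigma_j(w)\mid f_{j,w}(\sigma)>\theta\},\qquad
 T_w\ceq\{\tau\in\Sigma_{j+1}(w)\mid f_{j+1,w}(\tau)>\theta\}.
\]
Call $w$ \emph{good} if $\norm{\psi_w-\bar\psi}<\rho$ and $E(w,v)<\rho^2$ for all constraints $(w,v)$ leaving $w$. By \eqref{eq:total} and \cref{claim:profile}, at most $6D^2N\Delta/\rho^2$ vertices are not good.

\begin{claim}\label{claim:cover}
If $w$ is good, then $|T_w|=s$, and for every constraint $(w,v)$, restriction to $B(v,j)$ is a bijection from $T_w$ to $S_v$.
\end{claim}
\begin{claimproof}
We have $\psi_w(s)>\theta+\rho$ and $\psi_w(s+1)<\theta-\rho$. So $|T_w|=s$, and every entry of $f_{j+1,w}$, including the dummy entries, is at distance more than $\rho$ from $\theta$. Since $E(w,v)<\rho^2$, the vector $\tilde f_{w,v}$ exceeds $\theta$ exactly on $T_w$. By definition, it also exceeds $\theta$ exactly on $\iota(S_v)$. Hence $\iota$ maps $S_v$ bijectively onto $T_w$, and its inverse is restriction.
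\end{claimproof}

\proofsubparagraph{Averaging}
Since $1\le s<p$, we can divide by $s$ in $\F$. Define a labelling $y$ of $\Gamma$ by
\[
 y_v\ceq\frac1s\sum_{\sigma\in S_v}\sigma(v).
\]
Let $w$ be good and put $\bar\tau\ceq\frac1s\sum_{\tau\in T_w}\tau$. This is an affine combination of solutions of a linear system, so $\bar\tau$ is valid on $B(w,j+1)$. By \cref{claim:cover}, $y_v=\bar\tau(v)$ for every constraint $(w,v)$. Because of the loop, this includes $v=w$. So $y$ satisfies all $D$ constraints leaving $w$. We conclude that
\[
 \unsat(\Gamma)\le\frac{6D^2\Delta}{\rho^2}=\frac{3456\,D^2}{\eps^4}\cdot\frac{\unsat(\Gamma^J)}{J},
\]
which proves the theorem since $3456<2^{12}$.
\end{proof}

\section{Proofs Omitted from Section~\ref{sec:games}}\label{app:games}

\begin{proof}[Proof of \cref{lem:sparse}]
Take an instance $(C,R)$ of (F4). If $R>N^\eta$ and $C\ne\{0\}$, then it cannot be a NO-instance, and we replace $C$ by $\F^N$. After this, the minimum distance is at most $N^\eta$ in the YES-case and at least $N^{1-\eta}$ in the NO-case. Instances of bounded length can be solved directly and replaced by a longer full code or zero code. So we may assume that $N$ exceeds any given constant.

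Let $t\ceq\lceil4/\eta\rceil$. We introduce a variable $z_{i,\omega}$ for every $i\in[N]$ and every word $\omega$ over $[N]$ of length at most $t$. The empty word is denoted by $\emptyset$. We impose the following weighted \emph{conditions}.
\begin{itemize}
\item With weight $N^t$: $\sum_{i\in[N]}z_{i,\emptyset}=1$.
\item For all $i$ and all $\omega$ of length $j<t$, with weight $N^{t-j}$: the vector $(z_{i,\omega1},\dots,z_{i,\omega N})$ lies in $C$, and its $i$-th entry equals $z_{i,\omega}$.
\item For all $i$ and all $\omega$ of length $t$, with weight one: $z_{i,\omega}=0$.
\end{itemize}
The code is defined by at most $N$ parity checks. Using private variables for partial sums, we write each condition as at most $2N^2$ equations with at most three variables each. The system $S$ contains each of these equations as often as the weight prescribes. Thus a violated condition costs at least its weight, while a satisfied one costs nothing for suitable values of its private variables. For large $N$,
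\[
 N^t\le|S|\le2N^2(t+2)N^{t+1}\le N^{t+4}.
\]

\yescase Let $c\in C$ be a nonzero codeword of weight at most $N^\eta$. After scaling, $c_i=1$ for some $i$. For this $i$, put $z_{i,\omega}\ceq c_{\omega_1}\cdots c_{\omega_j}$ for every word $\omega=\omega_1\cdots\omega_j$. Put $z_{i',\omega}\ceq0$ for $i'\ne i$. Only equations of the third kind are violated, and their number is at most $N^{\eta t}\le|S|^\eta$.

\nocase Fix an assignment. We claim that if $z_{i,\omega}\ne0$ for a word $\omega$ of length $j$, then the conditions belonging to $i$ and to words with prefix $\omega$ cost at least $N^{(1-\eta)(t-j)}$. This is clear for $j=t$. Let $j<t$. If the condition of $(i,\omega)$ is violated, it alone costs at least $N^{t-j}$. Otherwise, $(z_{i,\omega1},\dots,z_{i,\omega N})$ is a nonzero codeword. It has at least $N^{1-\eta}$ nonzero entries, and the claim follows by induction.

Either the first condition is violated or some $z_{i,\emptyset}$ is nonzero. In both cases $\viol(S)\ge N^{(1-\eta)t}$. Since $\eta t\ge4$, we obtain $\unsat(S)\ge N^{-\eta t-4}\ge N^{-2\eta t}\ge|S|^{-2\eta}$.
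\end{proof}

\begin{proof}[Proof of \cref{lem:degree}]
The vertices of $\Gamma_S$ are the equations of $S$. Each equation has four \emph{slots}, and its label assigns a value to each slot. There are three kinds of constraints.
\begin{itemize}
\item Every vertex has a loop that checks its equation.
\item For every variable, we place the expander from (F1) on the slots that hold this variable. Each of its arcs requires the two slots to have equal values.
\item We place the expander from (F1) on the set of all vertices, with constraints that are always satisfied.
\end{itemize}
The game is regular of degree $1+4d_0+d_0=D_0$, and the first and third kinds make it expanding. An assignment to $S$ induces a labelling that violates only the loops of the violated equations. Hence $\viol(\Gamma_S)\le\viol(S)$.

Conversely, given a labelling, assign to each variable a most frequent value among its slots. For any other value, the set $T$ of its slots with this value contains at most half of its slots. Applying \eqref{eq:poincare} to the indicator function of $T$ shows that at least $|T|$ arcs leave $T$, and all of them are violated. So the number of slots that deviate from the assignment is at most the number of violated equality constraints. Every violated equation has a violated loop or a deviating slot. Hence $\viol(S)\le\viol(\Gamma_S)$.
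\end{proof}

\begin{proof}[Proof of \cref{lem:alphabet}]
We introduce a variable $T_u(x)$ for all $u\in V$ and $x\in\F^a$. For every constraint $(u,v,L,L',b)$, all $x,y\in\F^a$, and all $r\in\F^{2a+1}$, the system $S$ contains the two equations
\begin{align}
 T_u(x)+T_u(y)-T_u(x+y)&=0,\label{eq:lin}\\
 T_u(x+L^\top r)-T_u(x)+T_v(y+L'^\top r)-T_v(y)&=\langle r,b\rangle.\label{eq:con}
\end{align}
Thus $|S|=2p^{4a+1}|\Gamma|$.

\yescase For a labelling $z$, put $T_u(x)\ceq\langle x,z_u\rangle$. Only equations \eqref{eq:con} of violated constraints can fail, so $\viol(S)\le p^{4a+1}\viol(\Gamma)$.

\nocase Suppose that an assignment violates a $\beta_1$-fraction of the equations \eqref{eq:lin} and a $\beta_2$-fraction of the equations \eqref{eq:con}. For each $u$, let $\langle\cdot,z_u\rangle$ be a linear function closest to $T_u$, and let $\mu_u$ be the fraction of points on which the two differ. By (F2) and regularity, the mean of $\mu_u$ is at most $6\beta_1$.

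If $z$ violates $(u,v,L,L',b)$, then $\langle r,Lz_u+L'z_v-b\rangle\ne0$ for at least half of all $r$. Each of the four points in \eqref{eq:con} is uniformly distributed. So at least a fraction $\frac12-2\mu_u-2\mu_v$ of the equations \eqref{eq:con} of this constraint fail. Averaging over the constraints gives $\beta_2\ge\frac12\unsat(\Gamma)-24\beta_1$. Therefore $\unsat(\Gamma)\le96\cdot\frac12(\beta_1+\beta_2)$, and $\frac12(\beta_1+\beta_2)$ is the fraction of violated equations of $S$.
\end{proof}

\end{document}
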